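\documentclass{article}
\usepackage{latexsym}
\usepackage[all]{xy}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\age}{\mathrm{age}}

\begin{document}

\title{On motives for Landau-Ginzburg stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We attach two motives to a smooth Deligne-Mumford stack with a regular function, the second of which includes the twisted sectors. Both are Chow motives when the function is homogeneous of weight one with proper critical locus. Our main result is that the second motive is the same for all weakly coupled phases of a Calabi-Yau gauged model. The gauge group is any reductive group, and strictly semistable points are allowed. This gives a Landau-Ginzburg/Calabi-Yau correspondence for Chow motives, and the isomorphisms conjectured by Orlov and by Wang for varieties which are geometric phases of one model.
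\end{abstract}

\tableofcontents

\newpage

A gauged Landau-Ginzburg model (\cite{wi}) has two ingredients. One is a reductive group $G$ acting on a smooth variety $V$ with quotient $S$. Any two characters of $G$ then give a diagram of stacks
$$\xymatrix{
[V^{s}(\theta_{+})/G] \ar[r] \ar[dr] & [V/G] \ar[d] & [V^{s}(\theta_{-})/G] \ar[l] \ar[dl] \\
 & S & }$$
where $V^{s}(\theta)$ is the stable locus. The other is a function $w$ on $S$. The stacks $F_{\theta}=[V^{s}(\theta)/G]$, with the function $w$, are the \emph{phases} of the model. The critical locus of $w$ can be a projective variety in one phase and a fat point in another. It can also be a variety in two phases without these varieties being birational. Under a Calabi-Yau condition, all phases are nevertheless expected to have the same invariants. \\

For derived categories this is known in many cases, in particular for abelian $G$ (\cite{bfk,fk,hl}). Orlov conjectured that derived equivalent varieties have isomorphic rational Chow motives (\cite{or}), and Wang made the same conjecture for $K$-equivalent varieties (\cite{wa}). So one expects a motive common to all phases. On the level of cohomology this was established for hypersurfaces and complete intersections in weighted projective spaces (\cite{cr,cn}), and for $w=0$ there is the theorem of Yasuda on $K$-equivalent orbifolds (\cite{ya}). Isomorphisms of Chow motives are known for special flops (\cite{llw,roof}). Motivic integration does not give such isomorphisms, because cancellation is not known for Chow motives.

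Phases are usually stacks. To\"en showed in \cite{to} that a smooth proper Deligne-Mumford stack has two natural motives, $h$ and $h_{\chi}$, and that both are ordinary Chow motives. We extend them to motives $h(F,w)$ and $h_{orb}(F,w)$ of a stack with a function, and prove the following.

\begin{itemize}
\item If $w$ has weight one for an action of $\Gm$ and its critical locus is proper, both are Chow motives (theorem \ref{pure}).
\item The motive $h_{orb}(F_{\theta},w)$ is the same for all \emph{weakly coupled} characters $\theta$ of a Calabi-Yau model, that is, those for which the semistable critical points have finite stabilizers (theorem \ref{main}).
\item In particular, two smooth projective varieties which are geometric phases of one such model have isomorphic Chow motives (corollary \ref{orlov}).
\end{itemize}

No finite dimensionality of motives is assumed. The motive $h(F_{\theta},w)$ does depend on $\theta$, so the twisted sectors are needed. These results fall short of the conjectures of Orlov and Wang in general. They say nothing about equivalences which do not come from a gauged model, or about strongly coupled phases such as the Pfaffian one. \\

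The proof of theorem \ref{main} extends the sum over twisted sectors to the Artin stack $[V/G]$. The sum becomes an integral, for the Euler characteristic, over the conjugacy classes of a maximal compact subgroup. Unstable strata contribute zero to it (lemma \ref{euler}). We then lift this numerical identity to a category of motives over $S$ where cancellation holds, and only afterwards take vanishing cycles.

Several ingredients have precedents. For $G=\Gm$, lemma \ref{euler} is close to the combinatorics of \cite{cr}, and twisted points of Artin stacks are counted in \cite{gwz} by $p$-adic integration. Lemma \ref{cone} is Springer's contraction principle. Arguments like those of proposition \ref{tate} occur in \cite{es,wil}. The Hodge-theoretic analogue of theorem \ref{pure} is in \cite{dmss}, and the relation of motivic vanishing cycles to matrix factorizations is studied in \cite{brtv}. \\

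Section 1 contains what we need on relative motives. The two motives are studied in sections 2 and 3, and section 4 gives examples. \\

\textit{Notations:} The base field is $\C$ and all coefficients are rational. A variety is a reduced quasi-projective scheme, and $p$ denotes its structure map. A $DM$-stack is a smooth separated Deligne-Mumford stack of finite type whose moduli space is a variety. It need not be proper. Its Chow ring is $A^{*}(F)$ and its inertia stack is $I_{F}$.

\newpage

\begin{section}{Preliminaries on relative motives}

Let $D(S)$ be the triangulated category of constructible rational motives over a variety $S$, with its six operations (\cite{ay,cd}). We put $\LL=\one(-1)[-2]$ and $h(X)=p_{*}\one_{X}$. We will use the following properties.

\begin{itemize}
\item (\textit{Gluing}, \cite{cd}) A closed immersion $i$ with open complement $j$ gives a triangle $j_{!}j^{*}\rightarrow Id\rightarrow i_{*}i^{*}$. Morphisms at a generic point of $S$, and equalities between them, extend to a neighbourhood. Motives and morphisms over a field descend to finitely generated subfields. A motive with zero geometric fibres is zero.

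\item (\textit{Weights}, \cite{bo,he}) There is a weight structure on $D(S)$. The functors $f^{*},f_{!}$ preserve weights $\leq 0$, and $f_{*},f^{!}$ preserve weights $\geq 0$. The objects of weight zero form a karoubian category $\M(S)$, stable under twists by $\LL$, which contains $\one_{S}$ if $S$ is smooth. Over a point it is the category of Chow motives. Weights can be tested on the strata of a stratification, so belonging to $\M(S)$ is an \'etale local property.

\item (\textit{Extension}) If $A,B\in\M(S)$, every morphism $j^{*}A\rightarrow j^{*}B$ over an open subset extends to $S$. Indeed the obstruction lies in $Hom(i^{*}A,i^{!}B[1])$, which vanishes for weight reasons.

\item (\textit{Vanishing cycles}, \cite{ay,ay2}) Let $w : X\rightarrow \A^{1}$ have zero fibre $i : X_{0}\rightarrow X$. There is a nearby cycle functor $\Psi_{w} : D(X)\rightarrow D(X_{0})$, which factors through restriction to $X-X_{0}$, and a natural map $i^{*}\rightarrow\Psi_{w}$. We write $\phi_{w}$ for its fibre. These functors commute with smooth inverse images, projective direct images and the Betti realization. On $\A^{1}$, the functor $\phi_{Id}$ kills constant motives.
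\end{itemize}

\begin{lem}\label{coarse}
Let $F$ be a $DM$-stack of dimension $n$ with moduli space $M$.
\begin{enumerate}
\item The motive $\one_{M}$ is a direct factor of $\rho_{*}\one_{Y}$ for every resolution $\rho : Y\rightarrow M$. In particular it lies in $\M(M)$. Moreover $Hom(\LL^{m},h(M))\simeq A^{m}(F)$.
\item For a function $w$ on $F$, the motive $\phi_{w}\one_{M}$ is supported on the image of the locus $w=dw=0$.
\end{enumerate}
\end{lem}

\textit{Proof:} \'Etale locally on $M$ we have $F=[U/\Gamma]$, with $U$ smooth and $\Gamma$ finite. If $\pi : U\rightarrow M$ is the quotient map, then $\one_{M}=(\pi_{*}\one_{U})^{\Gamma}$ (\cite[\S 3.3]{cd}). This gives $(2)$, since $\phi_{w}\one_{U}$ vanishes where $w$ is smooth.

By duality we also have $p^{!}\one=(\pi_{*}\one_{U}(n)[2n])^{\Gamma}$. So the fundamental class $\one_{M}(n)[2n]\rightarrow p^{!}\one$ is an isomorphism. It factors through $\rho_{*}\one_{Y}(n)[2n]$, and it identifies $Hom(\LL^{m},h(M))$ with $CH_{n-m}(M)_{\Q}=A^{m}(F)$. $\Box$ \\

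\begin{lem}\label{cone}
Let $C$ be an affine variety contracted to a point $0$ by an action of $\Gm$. Let $f : N\rightarrow C$ be projective and equivariant, where $N$ is the moduli space of a $DM$-stack, and put $N_{0}=f^{-1}(0)$. Then $h(N)\simeq h(N_{0})$, and this is a Chow motive.
\end{lem}

\textit{Proof:} Let $j : C-\{0\}\rightarrow C$ be the inclusion. The fibre of $h(N)\rightarrow h(N_{0})$ is $p_{*}j_{!}j^{*}f_{*}\one$, which depends only on $N-N_{0}$. To compute it we may replace $N$ by
$$N'=((N-N_{0})\times\A^{1})/\Gm, \qquad t.(x,u)=(tx,t^{-1}u),$$
mapping to $C$ by $(x,u)\mapsto u.f(x)$. This map is proper, as $N'$ is proper over the weighted blow-up of $C$. Scaling $u$ retracts $N'$ onto its central fibre by an $\A^{1}$-homotopy, so the fibre we are computing is zero.

Finally, $h(N)$ has weights $\geq 0$ by lemma \ref{coarse}, and $h(N_{0})$ has weights $\leq 0$ because $N_{0}$ is proper. $\Box$ \\

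\begin{df}
We let $\T(S)\subset\M(S)$ be the full subcategory of motives whose geometric fibres are sums of powers of $\LL$.
\end{df}

The fibre of $A\in\T(S)$ at a point $x$, closed or not, is $\bigoplus_{m}W_{m}\otimes\LL^{m}$, where the $W_{m}$ are Artin motives over the residue field. Such objects form a semisimple category with finite dimensional $Hom$ spaces. Finite direct images preserve $\T$.

\begin{prop}\label{tate}
Let $A,B\in\T(S)$ and let $U\subset S$ be open.
\begin{enumerate}
\item The Krull-Schmidt theorem holds in $\T(S)$.
\item Every direct factor of $A|_{U}$ is the restriction of a direct factor of $A$.
\item If $A|_{U}\simeq B|_{U}$, then $A\simeq E\oplus A'$ and $B\simeq E\oplus B'$, with $A'|_{U}=B'|_{U}=0$.
\item If $A$ and $B$ have isomorphic fibres at every point, then $A\simeq B$.
\end{enumerate}
\end{prop}

\textit{Proof:} We first show that every $u\in End(A)$ is algebraic over $\Q$. This is true in each fibre. By gluing and noetherian induction, some nonzero polynomial in $u$ vanishes on each stratum of a finite stratification of $S$. An endomorphism which vanishes on each of $m$ strata has zero $m$-th power, by the gluing triangle.

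So $u$ is killed by a polynomial $t^{m}Q(t)$, where we may take $m\geq 1$, $Q(0)\neq 0$ and $Q(1)=0$. Choose a polynomial $e$ congruent to $0$ modulo $t^{m}$ and to $1$ modulo $Q$. Then $e(u)$ is an idempotent, and $u$ is invertible on its image and nilpotent on its kernel.

$(1)$ It follows that indecomposable objects have local endomorphism rings. The Betti realization kills no nonzero object of $\T(S)$, and takes values in a category with finite dimensional $Hom$ spaces. So every object is a finite sum of indecomposables.

$(2)$ Extend the idempotent over $U$ to some $u\in End(A)$, and take $e(u)$.

$(3)$ Extend the isomorphism and its inverse to $\alpha : A\rightarrow B$ and $\beta : B\rightarrow A$. Use the same polynomial $e$ for $\beta\alpha$ and $\alpha\beta$. Then $\alpha$ identifies the images of $e(\beta\alpha)$ and $e(\alpha\beta)$, and both idempotents are the identity over $U$.

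$(4)$ The isomorphism at a generic point extends to a nonempty open set $U$. Apply $(3)$. The fibres of $A'$ and $B'$ are isomorphic by semisimplicity, and both objects come from $\T(S-U)$. We conclude by noetherian induction. $\Box$ \\

The Grothendieck group of the additive category $\T(S)$ is thus a free module over $\mathbb{Z}[q,q^{-1}]$, where $q$ acts by $\LL$. We write $K(S)$ for its tensor product with $\Q(q)$. The indecomposable objects, taken up to twist, form a basis.

We will find relations in $K(S)$ by counting points. Any finite collection of varieties over $S$ has a model over a finitely generated ring $R\subset\C$, which we enlarge freely. For $R\rightarrow\mathbb{F}_{q}$, we let $|X|$ be the function on $S(\mathbb{F}_{q})$ counting the rational points in the fibres of $X\rightarrow S$. For a group $H$ we write $|H|=\#H(\mathbb{F}_{q})$.

\begin{lem}\label{count}
Let $f_{j} : N_{j}\rightarrow S$ be finitely many projective maps with $f_{j*}\one\in\T(S)$, and let $r_{j}\in\Q(q)$. If $\sum_{j}r_{j}(q)|N_{j}|=0$ for all $R\rightarrow\mathbb{F}_{q}$, then $\sum_{j}r_{j}[f_{j*}\one]=0$ in $K(S)$.
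\end{lem}

\textit{Proof:} After clearing denominators we have two sums $A,B$ of twists of the $f_{j*}\one$ with the same counting function. Let $x\in S$. The closure of $x$ has a dense open subset with a normal model over $R$ on which the $\ell$-adic cohomology sheaves of $A$ and $B$ are lisse. They vanish in odd degrees, and in degree $2m$ they have the form $W_{m}(-m)$ with $W_{m}$ of finite monodromy. By the trace formula and Chebotarev's theorem, the semisimple sheaves $\bigoplus_{m}W_{m}(-m)$ for $A$ and $B$ are isomorphic. Weights separate the values of $m$. So the fibres at $x$ are isomorphic, and proposition \ref{tate} gives $A\simeq B$. $\Box$

\end{section}

\begin{section}{First construction}

\begin{df}
A Landau-Ginzburg stack is a $DM$-stack $F$ with a function $w : F\rightarrow\A^{1}$. Its critical locus is the union of the components of the substack $dw=0$ on which $w$ vanishes. If $M$ is the moduli space of $F$, its motive is
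$$h(F,w):=p_{*}\phi_{w}\one_{M}.$$
We call $(F,w)$ graded if $\Gm$ acts on $F$ with $w(tx)=t\,w(x)$.
\end{df}

If $w=0$ we get $h(M)$, which we also write $h(F)$. For proper $F$ this is the first motive of \cite{to}, and the next theorem contains the fact that it is a Chow motive.

\begin{thm}\label{pure}
If $(F,w)$ is graded and its critical locus is proper, then $h(F,w)$ is a Chow motive.
\end{thm}

\textit{Proof:} Choose an equivariant projective completion of $M$ (\cite{su}), and let $\overline{M}$ be the closure of the graph of $w$ in its product with $\A^{1}$. Let $\rho : Y\rightarrow\overline{M}$ be an equivariant projective resolution. Then $w : Y\rightarrow\A^{1}$ is projective and equivariant.

Put $A=\phi_{w}\one_{M}$ and $B=\phi_{w}\rho_{*}\one_{Y}$, and let $j : M_{0}\rightarrow\overline{M}_{0}$ be the inclusion of zero fibres. By lemma \ref{coarse}, $A$ is a direct factor of $j^{*}B$ and has proper support. So the natural map $j_{!}A\rightarrow j_{*}A$ factors through $B$ and is an isomorphism. Hence $h(F,w)$ is a direct factor of
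$$p_{*}B=\phi_{Id}(E), \qquad E:=w_{*}\one_{Y}\in\M(\A^{1}).$$

As $w$ has weight one, $Y-Y_{0}\simeq Y_{1}\times\Gm$, and $Y_{1}$ is smooth and projective. So $E$ is constant over $\Gm$, with fibre $h(Y_{1})$. By the extension property there is a map $\sigma : p^{*}h(Y_{1})\rightarrow E$ which is an isomorphism over $\Gm$. Then $\Psi_{Id}(\sigma)$ is an isomorphism, and so is $i^{*}\rightarrow\Psi_{Id}$ on $p^{*}h(Y_{1})$. Therefore $i^{*}E\rightarrow\Psi_{Id}E$ has a section. Its fibre $\phi_{Id}(E)$ is then a direct factor of $i^{*}E=h(Y_{0})$, which is a Chow motive by lemma \ref{cone}. $\Box$ \\

\textit{Remark:} The grading cannot be dropped, since $h(\A^{1},x^{2})=\one[-1]$. \\

We call $(F,w)$ \emph{geometric of rank $r$} if its critical locus $Z$ is smooth of codimension $2r$, and the normal bundle has a subbundle $E$ of rank $r$ which is isotropic for the Hessian. The basic example comes from a section of a rank $r$ bundle on a $DM$-stack, transverse to zero and with zero locus $Z$. Here $F$ is the total space of the dual bundle, $w$ is the pairing with the section, and $E$ is tangent to the fibres.

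\begin{prop}\label{bott}
If $(F,w)$ is geometric of rank $r$, then $h(F,w)\simeq h(Z)\otimes\LL^{r}$.
\end{prop}

\textit{Proof:} We may suppose $r\geq 1$. First take $w=\sum_{m=1}^{r}x_{m}y_{m}$ on $\A^{2r}$. In the previous proof we can use
$$Y=\{\textstyle\sum_{m=1}^{r}x_{m}y_{m}=tx_{0}y_{0}\}\subset\mathbb{P}^{r}\times\mathbb{P}^{r}\times\A^{1}.$$
Its zero fibre is paved by affine spaces. So $\phi_{w}\one$, which is supported at the origin, is a sum of powers of $\LL$. Its Betti realization shows that it is $\LL^{r}$.

In general, $\phi_{w}\one_{M}$ is locally a direct factor of $\pi_{*}\phi_{w}\one_{U}$, for a chart $[U/\Gamma]$. By the Morse lemma, $w$ is \'etale locally on $U$ a smooth pull-back of the function just treated. So $\phi_{w}\one_{M}$ lies in $\T(\overline{Z})$, where $\overline{Z}$ is the moduli space of $Z$, and its fibres have the form $W\otimes\LL^{r}$. Up to shift, its Betti realization is the direct image of the local system of orientations of the Hessian on $Z$. This local system is trivialized by $E$. So every $W$ is trivial of rank one, and $\phi_{w}\one_{M}\simeq\one_{\overline{Z}}\otimes\LL^{r}$ by proposition \ref{tate}. $\Box$

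\end{section}

\begin{section}{Second construction}

If $g$ acts on a vector space $E$ with eigenvalues $e^{2\pi ia_{m}}$, where $0\leq a_{m}<1$, we put $\age(g|E)=\sum_{m}a_{m}$. Each component $F_{\alpha}$ of $I_{F}$ has an age $a_{\alpha}$, computed on the tangent spaces of $F$.

\begin{df}
If all the ages of $F$ are integers, the orbifold motive of $(F,w)$ is
$$h_{orb}(F,w):=\bigoplus_{\alpha}h(F_{\alpha},w)\otimes\LL^{a_{\alpha}}.$$
\end{df}

For $F$ proper and $w=0$ this is the usual orbifold motive $h_{orb}(F)$ (\cite{ftv}). It differs from the motive $h_{\chi}(F)$ of \cite{to} by the twists $\LL^{a_{\alpha}}$.

We will often use the following fact. If a diagonalizable group acts on a smooth variety and preserves $w$, a critical point of $w$ on the fixed locus is critical on the whole variety, because $dw$ is invariant. In particular the critical locus of $w$ on $I_{F}$ lies over the one on $F$. So $h_{orb}(F,w)$ is a Chow motive under the hypotheses of theorem \ref{pure}.

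\begin{prop}\label{bott2}
If $(F,w)$ is geometric of rank $r$, with integral ages, then $h_{orb}(F,w)\simeq h_{orb}(Z)\otimes\LL^{r}$.
\end{prop}

\textit{Proof:} The critical locus on $I_{F}$ is $I_{Z}$. Near a component with automorphism $g$, the pair $(I_{F},w)$ is geometric with isotropic bundle $E^{g}$. The normal bundle of $Z$ is an extension of $E^{\vee}$ by $E$, and
$$\age(g|E)+\age(g|E^{\vee})+\mathrm{rk}\,E^{g}=r.$$
Now apply proposition \ref{bott} near each component. $\Box$ \\

A \emph{gauged model} $(V,G,w)$ consists of a reductive group $G$, not necessarily connected, a smooth $G$-variety $V$ with a good quotient $V\rightarrow S$ onto a variety, and a function $w$ on $S$. The linear sigma models are those where $V$ is a representation. We call the model \emph{Calabi-Yau} if each stabilizer $G_{x}$ acts with the same determinant on $T_{x}V$ and on the Lie algebra $\mathfrak{g}$.

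A character $\theta$ defines open sets $V^{s}(\theta)\subset V^{ss}(\theta)$, locally over $S$. Stable points are those with finite stabilizer whose orbit is closed in $V^{ss}(\theta)$. So $F_{\theta}=[V^{s}(\theta)/G]$ is a $DM$-stack, with integral ages in the Calabi-Yau case. We call $\theta$ \emph{weakly coupled} if every point of $V^{ss}(\theta)$ with $w=dw=0$ has finite stabilizer. These points form a closed invariant subset of $V^{ss}(\theta)$, so they are then stable.

\begin{thm}\label{main}
Let $\theta_{+}$ and $\theta_{-}$ be weakly coupled characters of a Calabi-Yau gauged model. Then
$$h_{orb}(F_{\theta_{+}},w)\simeq h_{orb}(F_{\theta_{-}},w).$$
\end{thm}

\textit{Proof:} Embed $G$ in $G'=GL_{n}\times\Gm^{2}$, the last two components being $\theta_{\pm}$. Replacing $V$ by $G'\times_{G}V$ changes none of the stacks. So we suppose that $G$ is a product of general linear groups.

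Let $T$ be the diagonal torus, $T_{c}$ its maximal compact subgroup and $W$ the Weyl group. The centralizer $G_{g}$ of any $g\in T$ is connected. We identify rational characters and cocharacters of $T$ by a $W$-invariant scalar product. Over a finite affine cover of $S$, embed $V$ in representations of $G$. Let $\Xi$ be a finite $W$-stable set of characters containing their weights, the roots, and a basis of the character lattice.

We recall the stratification by instability (\cite{ki}, \cite[\S 2.1]{hl}). Let a connected reductive group $H$ act on a smooth variety $X$, projective over an affine one, with an ample linearization $\mu$. Then $X$ is a finite disjoint union of strata $H\times_{Q}Y$, of the following form.

\begin{itemize}
\item There is a cocharacter $\lambda$, with parabolic subgroup $Q$ and centralizer $L$, and a component $Z$ of $X^{\lambda}$. The semistable locus corresponds to $\lambda=0$.
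\item If $\lambda\neq 0$, twisting $\mu|_{Z}$ by a nonzero rational multiple of $\lambda$ gives a linearization $\mu'$ on which $\lambda$ acts trivially. If $\lambda=0$ we put $\mu'=\mu$. Let $Z^{o}\subset Z$ be the semistable locus for $L$ and $\mu'$.
\item The variety $Y$ is the set of points whose limit under $\lambda(t)$, as $t\rightarrow 0$, lies in $Z^{o}$. It is a bundle of affine spaces over $Z^{o}$, with fibre the positive weight part of the tangent space of $X$.
\end{itemize}

This commutes with localization by invariant functions, so it also applies over a base on which $H$ acts trivially. \\

For $g\in T_{c}$ and a component $U$ of $V^{g}$, put
$$a(g,U):=\age(g|T_{x}V)-\age(g|\mathfrak{g}), \qquad x\in U.$$
This is an integer by the Calabi-Yau condition. Cut $T_{c}$ into finitely many connected semialgebraic sets, according to which elements of $\Xi$ take the value $1$. On each of them $V^{g}$ and $G_{g}$ are constant, and $a(g,U)$ is continuous, hence constant. So for an invariant locally closed subset $X\subset V$ we can define a function on $S(\mathbb{F}_{q})$ by
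$$I(X):=\int_{T_{c}/W}\ \sum_{U\in\pi_{0}(V^{g})}q^{a(g,U)}\,\frac{|U\cap X|}{|G_{g}|}\ d\chi(g).$$
Here $\chi$ is the Euler characteristic with compact supports. The integral is a finite sum, and Fubini's theorem holds for semialgebraic maps.

\begin{lem}\label{euler}
For every character $\theta$ we have $I(V^{ss}(\theta))=I(V)$.
\end{lem}

\textit{Proof:} We show that $I(X)=0$ for a stratum $X=G\times_{Q}Y$ with $\lambda\neq 0$. The fixed locus of $g$ in $G/Q$ is a union of $G_{g}$-orbits, indexed by the orbits in $W.g$ of the Weyl group $W_{L}$ of $L$. So $[X^{g}/G_{g}]$ is the disjoint union of the stacks $[Y^{g'}/Q_{g'}]$, for $g'\in(W.g)/W_{L}$. Moreover $Y^{g}$ is a bundle of affine spaces over $(Z^{o})^{g}$, and $Q_{g}$ is an extension of $L_{g}$ by a unipotent group. This gives
$$I(X)=\int_{T_{c}/W_{L}}\ \sum_{U\in\pi_{0}((Z^{o})^{g})}q^{b(g,U)}\,\frac{|U|}{|L_{g}|}\ d\chi(g),$$
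where, for $x\in U$,
$$b(g,U)=\age(g|T_{x}V)+\dim(T_{x}V)^{g}_{\lambda>0}-\age(g|\mathfrak{g})-\dim\mathfrak{g}^{g}_{\lambda>0}.$$

Let $g$ move along a circle $g_{t}=g.\lambda(e^{2\pi it})$. Then $(Z^{o})^{g_{t}}$ and $L_{g_{t}}$ do not depend on $t$. Consider a common eigenvector of $g$ and $\lambda$, of weight $m$ for $\lambda$, on which $g_{t}$ acts by $e^{2\pi i(c+mt)}$. Up to sign, it contributes to $b$ the representative of $c+mt$ modulo $\mathbb{Z}$ in $(0,1]$ if $m>0$, and the representative in $[0,1)$ if $m\leq 0$. In every case this is a left continuous function of $t$.

So $b(g_{t},U)$ is a left continuous step function on a circle. Each level set is the whole circle or a finite disjoint union of half-open arcs, and so has Euler characteristic zero. By Fubini's theorem $I(X)=0$. $\Box$ \\

The next two lemmas express the terms of the integral through objects of $\T(S)$.

\begin{lem}\label{fibres}
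Let a connected reductive group $H$ act on a smooth affine variety $U$. Let $P$ be the flag variety of $H$, with an ample linearization. Suppose that the semistable points of $U\times P$ have finite stabilizers, and let $N$ be their quotient. Then $f : N\rightarrow U/\!/H$ is projective and $f_{*}\one\in\T(U/\!/H)$.
\end{lem}

\textit{Proof:} The map is projective by construction, so $f_{*}\one$ has weight zero by lemma \ref{coarse}. The algebraic closure of any residue field is isomorphic to $\C$, so it is enough to study a closed fibre.

By Luna's slice theorem (\cite{lu}), a fibre of $U\rightarrow U/\!/H$ has the form $H\times_{H'}\mathcal{N}$, where $H'$ is reductive and $\mathcal{N}$ is the null cone of a representation $U'$. So the fibre of $f$ is the central fibre $N'_{0}$ of
$$N':=(U'\times P)^{ss}/\!/H'\longrightarrow U'/\!/H'.$$
The semistable points with infinite stabilizer have a closed conic image in $U'/\!/H'$. This image misses the vertex, so there are no such points. By lemma \ref{cone}, $h(N'_{0})\simeq h(N')$ is a Chow motive.

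By lemma \ref{coarse} and \cite{eg}, its Chow groups are quotients of the equivariant groups $A^{m}_{H'}(U'\times P)=A^{m}_{H'}(P)$. These are finite dimensional, as one sees by restricting to a maximal torus of $H'$ and using Schubert cells. A complex Chow motive with finite dimensional Chow groups is a sum of powers of $\LL$ (\cite{kim}). $\Box$ \\

Fix now $\theta\in\{\theta_{+},\theta_{-}\}$. Let $\pi : M\rightarrow S$ be the quotient of $V^{ss}$, which is projective over $S$, and let $M^{s}\subset M$ be the moduli space of $F_{\theta}$. The image $C$ of the semistable points with $w=dw=0$ is closed in $M$ and contained in $M^{s}$.

\begin{lem}\label{flags}
Let $g\in T_{c}$, let $U$ be a component of $V^{g}$, and put $H=G_{g}$. Let $P$ be the flag variety of $H$, with $c(q)$ points over $\mathbb{F}_{q}$. There are finitely many projective maps $f_{j} : N_{j}\rightarrow M$, $j\geq 0$, and $r_{j}\in\Q(q)$, such that the following holds, with $B_{j}=f_{j*}\one$.
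\begin{enumerate}
\item We have $c(q)\,|U\cap V^{ss}|/|H|=|N_{0}|+\sum_{j>0}r_{j}(q)|N_{j}|$.
\item We have $B_{j}\in\T(M)$ and $\pi_{*}B_{j}\in\T(S)$.
\item The motive $\phi_{w}B_{0}$ is supported on $C$, and $\phi_{w}B_{j}=0$ for $j>0$.
\item Over $M^{s}$ we have $B_{0}\simeq c(\LL)\otimes\nu_{*}\one$, where $\nu$ is the finite map $(U\cap V^{s})/H\rightarrow M^{s}$.
\end{enumerate}
\end{lem}

\textit{Proof:} Call a subtorus of $T$ special if it is the identity component of an intersection of kernels of elements of $\Xi$. There are finitely many special tori, and they include the connected stabilizers in $T$ of the points of $V\times P$. Choose a character $\mu$ of $T$, ample on $P$, with the following property. For every special $T'$ and every $u\in W$, the orthogonal projection of $u\mu$ to the cocharacters of $T'$ is killed by no element of $\Xi$ which is nontrivial on $T'$. This excludes only finitely many hyperplanes.

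Stratify $(U\cap V^{ss})\times P$ by instability for $\mu$, over the base $M$. For a stratum with data $\lambda,L,Z$, let $T_{\lambda}$ be the smallest special torus containing $\lambda$. It is central in $L$ and acts trivially on $Z$. We claim that $L/T_{\lambda}$ has finite stabilizers on $Z^{o}$.

It is enough to consider a point $z$ with closed orbit, whose stabilizer is reductive. After conjugation in $L$, a maximal torus $T'$ of this stabilizer lies in $T$. It is special and contains $\lambda$. It acts on the fibre of $\mu$ at $z$ through some $u\mu$, and trivially on the fibre of $\mu'$ because $z$ is semistable. So the projection of $u\mu$ is a multiple of $\lambda$. By the choice of $\mu$, every element of $\Xi$ which kills $\lambda$ is trivial on $T'$. Thus $T'=T_{\lambda}$. A connected reductive group with a central maximal torus is that torus, which proves the claim.

Let the $N_{j}$ be the quotients $Z^{o}/L$, with $N_{0}$ (possibly empty) corresponding to $\lambda=0$. By Lang's theorem $|Z^{o}|/|L|=|N_{j}|/(q-1)^{\dim T_{\lambda}}$. Summing over the strata gives $(1)$.

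For $(2)$, write $Z=(U'\cap V^{ss})\times P'$, where $U'$ is a component of the fixed locus of $g$ and $\lambda$, and $P'$ is the flag variety of $L$. Recall that if $D\subset G$ is diagonalizable and $X$ is an affine $G$-variety, then $X^{D}/\!/Z_{G}(D)$ is finite over $X/\!/G$ (\cite{lu2}). Applying lemma \ref{fibres} to $L/T_{\lambda}$ over affine open subsets of $M$, we find that $f_{j}$ is projective and $B_{j}\in\T(M)$.

On the other hand, for $m\gg 0$ the set $Z^{o}$ is the semistable locus of $U'\times P'$ over $S$ for $m\theta+\mu'$. Indeed, the Hilbert-Mumford criterion involves finitely many piecewise linear inequalities. For large $m$ they say that the $\theta$-weights are nonnegative, and that the $\mu'$-weights are nonnegative where the $\theta$-weights vanish. Lemma \ref{fibres}, applied over affine open subsets of $S$, now gives $\pi_{*}B_{j}\in\T(S)$.

A critical point of $w$ on $Z^{o}$ lies over a critical point in $V^{ss}$ which is fixed by $\lambda$. As $\theta$ is weakly coupled, $(3)$ follows from lemma \ref{coarse}.

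Over $M^{s}$ no nontrivial cocharacter has a limit, so all points are semistable for $\mu$. There $N_{0}$ is the moduli space of a bundle with fibre $P$ over $[(U\cap V^{s})/H]$. Choose monomials in first Chern classes of line bundles which give a basis of $A^{*}(P)$. They define a map from $c(\LL)$ to the direct image of $\one_{N_{0}}$ on $(U\cap V^{s})/H$. The geometric fibres of $N_{0}$ are quotients of $P$ by finite subgroups of $H$, and these act trivially on $h(P)$. So the map is an isomorphism, which gives $(4)$. $\Box$ \\

We can now finish the proof of the theorem. Call an object of $\T(S)$ \emph{null} if it is killed by $\phi_{w}$. Let $K_{0}\subset K(S)$ be the span of the null objects. It is spanned by a subset of the basis of indecomposables.

Write the integral as a finite sum over pairs $\alpha=(g,U)$,
$$I(V^{ss})=\sum_{\alpha}e_{\alpha}\,q^{a_{\alpha}}\,\frac{|U\cap V^{ss}|}{|G_{g}|}, \qquad e_{\alpha}\in\mathbb{Z}, \quad a_{\alpha}=a(g,U).$$
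Only finitely many classes $g\in T_{c}/W$ fix a stable point, and we take each of these as a separate piece of the domain of integration. The pairs with $U\cap V^{s}\neq\emptyset$ then have $e_{\alpha}=1$. They index the components $F_{\alpha}=[(U\cap V^{s})/G_{g}]$ of the inertia stack of $F_{\theta}$, and $a_{\alpha}$ is the age of $F_{\alpha}$.

Apply lemma \ref{flags} to each $\alpha$, and write $c_{\alpha},\nu_{\alpha},B_{\alpha}$ for $c,\nu,B_{0}$. By lemma \ref{euler}, $I(V^{ss}(\theta_{+}))=I(V^{ss}(\theta_{-}))$. So lemma \ref{count} shows that the class
$$\sum_{\alpha}e_{\alpha}\,q^{a_{\alpha}}\,\frac{[\pi_{*}B_{\alpha}]}{c_{\alpha}(q)}\ \in\ K(S)/K_{0}$$
is the same for $\theta_{+}$ and $\theta_{-}$.

If $U\cap V^{s}$ is empty, $\pi_{*}B_{\alpha}$ is null. Otherwise, proposition \ref{tate} gives a direct factor $A_{\alpha}$ of $B_{\alpha}$ which restricts to $\nu_{\alpha*}\one$ over $M^{s}$. By the same proposition, $B_{\alpha}$ and $c_{\alpha}(\LL)\otimes A_{\alpha}$ are isomorphic up to direct factors which vanish on $M^{s}$. The vanishing cycles of these factors are supported on $C\subset M^{s}$, so they are zero. The class above is therefore the class of
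$$A_{\theta}:=\bigoplus_{\alpha}\pi_{*}A_{\alpha}\otimes\LL^{a_{\alpha}},$$
where the sum is now over the components of the inertia stack. Since $\phi_{w}A_{\alpha}$ is supported on the closed subset $C$ of $M$, we also have
$$p_{*}\phi_{w}A_{\theta}\simeq\bigoplus_{\alpha}h(F_{\alpha},w)\otimes\LL^{a_{\alpha}}=h_{orb}(F_{\theta},w).$$

We have shown that $[A_{\theta_{+}}]=[A_{\theta_{-}}]$ modulo $K_{0}$. By the Krull-Schmidt theorem, each indecomposable which is not null has the same multiplicity in $A_{\theta_{+}}$ and in $A_{\theta_{-}}$. So $\phi_{w}A_{\theta_{+}}\simeq\phi_{w}A_{\theta_{-}}$, and applying $p_{*}$ proves the theorem. $\Box$ \\

\begin{cor}\label{orlov}
Suppose that two weakly coupled phases of a Calabi-Yau gauged model are geometric, with nonempty proper critical loci $Z_{+}$ and $Z_{-}$. Then $h_{orb}(Z_{+})\simeq h_{orb}(Z_{-})$. If $Z_{+}$ and $Z_{-}$ are varieties, their Chow motives are isomorphic.
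\end{cor}

\textit{Proof:} Theorem \ref{main} and proposition \ref{bott2} give
$$h_{orb}(Z_{+})\otimes\LL^{r_{+}}\simeq h_{orb}(Z_{-})\otimes\LL^{r_{-}}.$$
The lowest degrees of the two realizations are $2r_{+}$ and $2r_{-}$, so $r_{+}=r_{-}$. $\Box$ \\

\textit{Remark:} The two varieties therefore have isomorphic rational Chow groups and higher Chow groups in each codimension, and isomorphic rational Hodge structures. Finite dimensionality of the motive, or the Hodge conjecture, holds for one if and only if it holds for the other.

\end{section}

\begin{section}{Examples}

In the three models below $V$ is a representation of $G$ with trivial determinant, and $\det\mathfrak{g}$ is trivial too. So the Calabi-Yau condition holds.

\begin{enumerate}

\item \textit{Hypersurfaces} \\

Let $f(x_{1},\dots,x_{n})$ have an isolated critical point, and be homogeneous of degree $d=\sum_{m}a_{m}$ for positive weights $a_{m}$ with no common factor. Let $\Gamma\subset SL_{n}$ be a finite group, possibly non-abelian, which preserves $f$, commutes with the weight action of $\Gm$, and contains its subgroup $\mu_{d}$.

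Take $V=\A^{n}\times\A^{1}$, where the last coordinate $y$ has weight $-d$ and is fixed by $\Gamma$. Let $G$ be generated by $\Gm$ and $\Gamma$, and let $w=yf(x)$. The phase $x\neq 0$ is geometric of rank one, with critical locus
$$Z=[(\{f=0\}-\{0\})/G].$$
The phase $y\neq 0$ is $([\A^{n}/\Gamma],f)$. We get an isomorphism of Chow motives
$$h_{orb}(Z)\otimes\LL\simeq\bigoplus_{g}h([(\A^{n})^{g}/\Gamma_{g}],f)\otimes\LL^{\age(g)},$$
where $g$ runs over the conjugacy classes of $\Gamma$ and $\Gamma_{g}$ is its centralizer. This is the motivic form of the correspondence of \cite{cr}. For a quintic threefold, the four nontrivial elements of $\mu_{5}$ contribute $\LL\oplus\LL^{2}\oplus\LL^{3}\oplus\LL^{4}$. So theorem \ref{main} is false for $h$. \\

\item \textit{Double mirrors} \\

Let $A$ be a finite subset of a lattice $N$, which spans $N_{\Q}$ and on which some integral linear form takes the value $1$. Take $V=\A^{A}$ and let $G$ be the kernel of $\Gm^{A}\rightarrow N\otimes\Gm$. Each regular triangulation of the convex hull of $A$, with vertices in $A$, gives a phase without strictly semistable points. Let
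$$w=\sum_{m}c_{m}\prod_{a\in A}x_{a}^{\langle m,a\rangle},$$
for finitely many integral linear forms $m$ which are nonnegative on $A$.

Suppose that $e_{1},\dots,e_{r}\in A$ are vertices of every maximal simplex, and that $\langle m,e_{1}+\dots+e_{r}\rangle=1$ for all $m$ in the sum. Then the phase is a sum of $r$ line bundles over a toric stack, and $w$ is linear on the fibres. So $w$ defines a complete intersection in that toric stack. Different decompositions of one vector as $e_{1}+\dots+e_{r}$ give the double mirrors of the Batyrev-Borisov construction, whose derived categories are compared in \cite{fk}. By corollary \ref{orlov}, any two complete intersections obtained in this way from the same $w$ have isomorphic orbifold Chow motives, provided they are proper and cut out transversally. \\

\item \textit{Grassmannians} \\

Let $E$ have dimension $k+1$, with $k\geq 2$. Take $G=GL(E)$ and
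$$V=Hom(E,\C^{2k+1})\oplus Hom(E,(\det E)^{2}),$$
and write $(B,\omega)$ for a point of $V$. The invariants of $SL(E)$ are generated by the coordinates of $\wedge^{k+1}B$ and of $\omega\wedge(\wedge^{k}B)$, which have opposite weights. Let $w$ be a general bilinear form in these two sets of coordinates.

One phase is the locus where $B$ is injective. It is the total space of $\mathcal{U}^{\vee}(-2)$ on $Gr(k+1,2k+1)$, where $\mathcal{U}$ is the tautological subbundle. The other is the locus where $\omega\neq 0$ and $B$ is injective on $\ker\omega$. It is the total space of $\mathcal{Q}(-2)$ on $Gr(k,2k+1)$, where $\mathcal{Q}$ is the quotient bundle. On both, $w$ is linear on the fibres. The critical loci $Z_{+}$ and $Z_{-}$ are smooth zero loci of sections of $\mathcal{U}(2)$ and $\mathcal{Q}^{\vee}(2)$. They have dimension $k^{2}-1$ and trivial canonical bundle, and
$$h(Z_{+})\simeq h(Z_{-}).$$
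For $k=2$ these are the non-birational Calabi-Yau threefolds of \cite{kr}.

\end{enumerate}

\end{section}

\end{document}
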